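# Strong well-posedness of the Keller–Segel particle system through binary collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence and pathwise uniqueness for the Keller–Segel system of $N$ planar Brownian particles, for every attraction strength $\theta<N/2$, up to the first triple collision. The solution is global when $\theta\le 2(N-2)/(N-1)$. This covers every subcritical $\theta<2$ once $N$ is large. We also show that, in every dimension $d\ge2$, the equation $dX=dB-cX|X|^{-2}dt$ with $c>0$ is strongly well posed from every starting point if and only if $c<(d-1)/2$. The proofs compare two solutions in harmonic coordinates, using an explicit Lyapunov function.

## 1. Introduction

The Keller–Segel particle system is

$$dX^i_t=dB^i_t-\frac{\theta}{N}\sum_{j\ne i}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt,\qquad X^i_t\in\mathbb R^2,\quad 1\le i\le N. \tag{KS}$$

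Its mean-field equation has critical parameter $\theta=2$. The difference of two nearby particles is modelled, with $d=2$ and $c=\theta/N$, by the equation with Hardy drift

$$dX_t=dB_t-c\,\frac{X_t}{|X_t|^2}\,dt,\qquad X_t\in\mathbb R^d. \tag{H}$$

We set $x/|x|^2=0$ at $x=0$. A *solution* is a continuous adapted process satisfying the equation with absolutely convergent drift integrals. Filtrations satisfy the usual conditions. By the occupation times formula, a solution spends zero time on the singular set. That set is nevertheless visited: in (KS), pairs collide with positive probability for every $\theta>0$ [FJ].

### Previous results

Fournier and Jourdain [FJ] constructed weak solutions of (KS) for $\theta<N/2$, up to the first triple collision. For $N\ge3$ they showed that this time is infinite exactly when $\theta\le2(N-2)/(N-1)$. They also proved uniqueness in law for $N=2$. Cattiaux–Pédèches [CP] and Fournier–Tardy [FT] developed a Dirichlet form theory.

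In November 2026, Tardy [T] proved weak existence and uniqueness *in law* up to blow-up, for $N>3\theta$ outside a discrete set of values of $N/\theta$. He notes in [T, §1.6] that strong existence is known only for very small $\theta$ relative to $N$. Strong well-posedness is known for signed Coulomb particles that are removed when they collide [vM].

For (H), the theories of Krylov [Kr], Kinzebulatov–Madou [KM], Boutiah–Kinzebulatov [BK] and Luo–Zhao [LZ] give strong solutions from every starting point when $d\ge3$ and $c$ is sufficiently small. Smallness cannot be dropped for general scale-critical drifts: [LZ] gives an example with uniqueness in law and no strong solution.

### New results

Let $E\subset(\mathbb R^2)^N$ be the open set of configurations in which no three particles coincide. We consider solutions of (KS) on $[0,\tau)$, where $\tau$ is the limit of the exit times from compact sets exhausting $E$. Since $d|X|^2=2X\cdot dB+(2N-\theta(N-1))\,dt$, there is no escape to infinity. So $\tau$ is the triple collision time of [FJ].

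**Theorem 1.** *Let $N\ge2$ and $0<\theta<N/2$. For every initial configuration in $E$, (KS) has a strong solution on $[0,\tau)$, and pathwise uniqueness holds among all solutions on $[0,\tau)$. If $N=2$ or $\theta\le2(N-2)/(N-1)$, then $\tau=\infty$ almost surely.*

This is the whole parameter range of the weak existence theorem of [FJ].

**Theorem 2.** *Let $d\ge2$ and $c>0$.*

1. *If $c<(d-1)/2$, then (H) has a strong solution from every starting point, including $0$, and pathwise uniqueness holds among all solutions.*
2. *If $c\ge(d-1)/2$, then (H) has no solution started at $0$.*

Part 2 is the familiar Bessel obstruction (see [FJ] for $d=2$), included to show that part 1 is sharp. We make no claim beyond a collision of three or more particles, nor about principal-value solutions of (H) for $c>(d-1)/2$.

### Method

Mian [M] studies the three-dimensional point interaction diffusion through a harmonic map that behaves like $|x|x$ near $0$. This map turns the process into a martingale even across its visits to the origin. The device has a planar predecessor in [CM] and is a form of Zvonkin's transformation [Z]. In [M] it is applied to one path, to recover the driving noise. We apply it to two paths with the same noise.

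For (H), put

$$\kappa=c-\frac{d-2}{2},\qquad \delta=d-2c=2-2\kappa,\qquad \gamma=\kappa+\sqrt{\kappa^2+d-1}>1 .$$

Then $|X|^2$ is a squared Bessel process of dimension $\delta$. Let $L=\frac12\Delta-c|x|^{-2}x\cdot\nabla$. Since $\gamma^2-2\kappa\gamma=d-1$, the map

$$\Phi(x)=|x|^{\gamma-1}x$$

satisfies $L\Phi=0$. For $d=3$ and $c=1$ it equals $|x|x$.

We construct a function comparable to $|\Phi(x)-\Phi(x')|^q$ that is strictly superharmonic for the two-point motion off the diagonal. This alone would not stop two solutions from separating when both sit at $0$. To exclude that, we need the homogeneity $q\gamma$ to exceed the excursion exponent $2\kappa$. Reaching this exponent requires the corrector of Section 2. A one-dimensional relative of this difficulty is treated in [BBC].

## 2. The Lyapunov function

Constants $C$ may depend on $d$ and $c$. Write $\partial=\nabla_x+\nabla_{x'}$. Two solutions of (H) with the same noise have generator

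$$\mathcal L=\tfrac12\,\partial\cdot\partial-c\frac{x}{|x|^2}\cdot\nabla_x-c\frac{x'}{|x'|^2}\cdot\nabla_{x'} .$$

Set

$$M=\Phi(x)-\Phi(x'),\qquad D=|x-x'|,\qquad \rho^2=|x|^2+|x'|^2 .$$

If $f$ is smooth off $0$ and homogeneous of degree $k>0$, then

$$|f(x)-f(x')|\le C_f\,\rho^{k-1}D,\qquad\text{and moreover}\qquad |M|\asymp\rho^{\gamma-1}D. \tag{1}$$

To see this, scale to $\rho=1$. For $D\ge1/4$ use compactness. For $D<1/4$ integrate along the segment from $x$ to $x'$, which stays away from $0$, and use that $\nabla\Phi$ is symmetric with $\nabla\Phi\ge|x|^{\gamma-1}I$.

**Proposition 3.** *Let $c>0$ and $0\le\kappa\le1/2$. There exist $q$ with $2\kappa<q\gamma<2$, a constant $c_0>0$, and a function $F\asymp|M|^q$ on $\{x\ne x'\}$ with the following properties. It is a smooth function of*

$$\Phi(x),\quad \Phi(x'),\quad |x|^\gamma,\quad |x'|^\gamma,\quad |x|^2,\quad |x'|^2, \tag{2}$$

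*and for $x,x'\neq0$,*

$$\mathcal LF\le-c_0F/\rho^2,\qquad |\partial F|\le CF/\rho,\qquad|\nabla_xF|\le CF/D. \tag{3}$$

### 2.1 The generator in suitable coordinates

Let

$$P=|x||x'|,\qquad m=\tfrac12\log P,\qquad \ell=\log\frac{|x|}{|x'|},\qquad z=\frac{x\cdot x'}{P},\qquad w_1=\cosh\ell-z .$$

Direct differentiation gives

$$
\begin{gathered}
P|\partial\ell|^2=2w_1,\qquad P|\partial z|^2=2w_1(1-z^2),\qquad\partial\ell\cdot\partial z=0,\\
P|\partial m|^2=\tfrac12(\cosh\ell+z),\qquad P\,\partial m\cdot\partial\ell=-\sinh\ell,\qquad P\,\partial m\cdot\partial z=1-z^2,\\
P\mathcal L\ell=2\kappa\sinh\ell,\qquad P\mathcal Lm=-\kappa\cosh\ell,\qquad P\mathcal Lz=-(d-1)zw_1+(d-2)(1-z^2).
\end{gathered}
$$

Hence, for $h=h(\ell,z)$ and any value of $\kappa$,

$$P\mathcal Lh=w_1\big[h_{\ell\ell}+(1-z^2)h_{zz}-(d-1)zh_z\big]+2\kappa\sinh\ell\;h_\ell+(d-2)(1-z^2)h_z. \tag{4}$$

Introduce the parameters

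$$
\begin{gathered}
s=1/\gamma,\qquad a=s^2,\qquad \nu=\kappa s,\qquad r=(d-1)a=1-2\nu,\\
b=2ca=(1-s)(r+s),\qquad b_0=ra+(1-r)s,
\end{gathered}
$$

and the variables

$$A=\cosh\gamma\ell,\qquad w=A-z,\qquad \varpi=w/w_1 .$$

Note that $|M|^2=2P^\gamma w$. For $h=h(A,z)$, the formulas above give $\mathcal L(P^\kappa h)=\gamma^2w_1P^{\kappa-1}\mathcal Hh$, where

$$\mathcal Hh=(A^2-1)h_{AA}+Ah_A+a(1-z^2)h_{zz}-rzh_z+b\varpi\frac{1-z^2}{w}h_z-\nu^2h .$$

Use the identities $A^2-1=w(A+z)-(1-z^2)$ and $(1-\nu)(1-a)-b=\nu(1-s)^2$. They give

$$\mathcal H(w^\nu)=\nu w^\nu\,\frac{1-z^2}{w^2}\,\big[\nu(1-s)^2-b(\varpi-1)\big]. \tag{5}$$

When $\nu=0$, the corresponding identity is $\mathcal H\log w=-b(\varpi-1)(1-z^2)/w^2$.

Thus $|M|^{2\nu}=2^\nu P^\kappa w^\nu$, which has the borderline homogeneity $2\kappa$, is superharmonic except where $\varpi$ is close to $1$. We correct it using

$$u=\frac{A-1}{w}=\frac{(|x|^\gamma-|x'|^\gamma)^2}{|M|^2},\qquad y=\frac{A-1}{A+1}=\Big(\frac{|x|^\gamma-|x'|^\gamma}{|x|^\gamma+|x'|^\gamma}\Big)^2,\qquad \omega=\frac{1+z}{A+1}.$$

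All three lie in $[0,1]$. Write

$$v=u-y=u\omega,\qquad\bar u=1-u,\qquad\bar y=1-y=\bar u+v,\qquad\Pi=\bar u\omega .$$

Since $\cosh\ell-1\le a(A-1)$, we have $w_1\le w(au+\bar u)$. That is,

$$\varpi\ge\frac1{1-(1-a)u}. \tag{6}$$

We also have

$$
\begin{gathered}
u_A=\frac{\bar u}w,\qquad u_z=\frac uw,\qquad y_A=\frac{\bar y}{A+1},\\
1-\omega=\frac{w\bar y}2,\qquad (1-\omega)\frac{A^2-1}{w^2}=u,\qquad(1-\omega)\frac{1-z^2}{w^2}=\Pi .
\end{gathered}
$$

By the product rule and (5),

$$2(1-\omega)w^{-\nu}\mathcal H(w^\nu\phi)=\mathcal A\phi+2\nu\Pi\big[\nu(1-s)^2-b(\varpi-1)\big]\phi, \tag{7}$$

where

$$\frac{\mathcal A}{2(1-\omega)}=(A^2-1)\partial_A^2+\Big[A+2\nu\frac{A^2-1}{w}\Big]\partial_A+a(1-z^2)\partial_z^2+\Big[-rz+(b\varpi-2\nu a)\frac{1-z^2}{w}\Big]\partial_z .$$

If $\phi=\phi(u,y)$ is affine in $y$, the chain rule gives

$$\mathcal A\phi=\mathcal A_0\phi+2b(\varpi-1)u\Pi\,\phi_u, \tag{8}$$

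where

$$
\begin{aligned}
\mathcal A_0\phi={}&\big[\bar u(\bar u-v)-ru\bar y+2b_0\bar uv\big]\phi_u+(1-\omega)\bar y(\bar u+3v-2ru)\,\phi_y\\
&+2u\bar u(\bar u+av)\,\phi_{uu}+4\bar uy\bar y\,\phi_{uy}.
\end{aligned} \tag{9}
$$

### 2.2 A polynomial inequality

Assume $0\le\kappa\le1/2$. Equivalently, $r\le1$ and $r+s\ge1$. Define

$$K=\frac{2(1+s)(r+s)}{1-r}\quad\text{if }\kappa>0,\qquad K=10\quad\text{if }\kappa=0 .$$

Since $c>0$, the case $\kappa=0$ occurs only for $d\ge3$.

**Lemma 4.** *Let $k=1-\frac34u^2$ and $g=(u-y)k$. There is $c_1>0$ such that, for all $(u,\omega)\in[0,1]^2$,*

$$\mathcal A_0g-\Pi+Ku\Pi\big(1+(1-a)u\big)\ge c_1u\bar y . \tag{10}$$

*Proof.* We first bound the parameters.

- **Case $d=2$.** Here $r=a$, so $s>0.618$ and $a>0.38$. Also $K=2s(1+s)/(1-s)$. The ratio $K/a$ increases for $s\ge\frac12$, which gives $K\ge13.7a$. Further, $K(1-a)=2s(1+s)^2\ge3.2$, and $b_0=s-s^3(1-s)$ lies in $[\frac12,\,a+\frac14]$.
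- **Case $d\ge3$.** Here $a\le r/2$, $\;r\ge\max(2s^2,1-s)\ge\frac12$, and $0\le b_0\le s<0.72$. If $\kappa>0$, then $K\ge2+\frac2{1-r}\ge2+8r$. If $\kappa=0$, then $K=2+8r$. So $K(1-a)\ge(2+8r)(1-\frac r2)\ge3.2$.

In both cases $r\ge3/8$ and $K\ge5$.

From (9),

$$
\begin{aligned}
\mathcal A_0g={}&\Pi\big\{(1-6u+4v)k+u(5-9u+3v)k'+2u^2\bar uk''+2au^2(2k'+vk'')+2b_0u(k+vk')\big\}\\
&-3(1-\omega)v^2k+ru\bar y\big[(1-2\omega)k-vk'\big].
\end{aligned}
$$

By continuity we may assume $0<u,\omega<1$. Let $\Psi$ be the left side of (10) divided by $u\Pi$. Since $\bar y/\Pi=1/\omega+u/\bar u$, we must show that $\Psi\ge c_1(1/\omega+u/\bar u)$. Substitute for $k$, writing $k=(1-u^2)+u^2/4$ in the terms with denominator $\bar u$. This gives

$$
\begin{aligned}
\Psi={}&K+K(1-a)u-6+4\omega-\tfrac{45}4u+21u^2-\tfrac{15}2u^2\omega-3au^2(2+\omega)\\
&+b_0\big(2-\tfrac32u^2-3u^2\omega\big)+r\big[(\omega^{-1}-2)k+\tfrac32u^2\big]\\
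&+u(1+u)\big[r(1-2\omega)-3\omega(1-\omega)\big]+\frac{u^3}{4\bar u}\big[r(1+4\omega)-3\omega(1-\omega)\big].
\end{aligned}
$$

As $r\ge3/8$, the last bracket is at least $3(\omega-\frac14)^2+\frac3{16}$. In the other terms use $K(1-a)\ge3.2$, $\;\omega(1-\omega)\le\frac14$, and the identity

$$\omega^{-1}=5-\tfrac{25}4\omega+(1-\tfrac52\omega)^2/\omega .$$

We obtain

$$\Psi\ge(1-\omega)\Psi_0+\omega\Psi_1+\frac{3(1-\frac52\omega)^2}{32\,\omega}+\frac{3u^3}{64\,\bar u}, \tag{11}$$

where

$$
\begin{aligned}
\Psi_0&=K-6-8.8u+20.25u^2-6au^2+b_0(2-1.5u^2)+r(3+u+0.25u^2),\\
\Psi_1&=K-2-8.8u+12.75u^2-9au^2+2b_0(1-u^2)-2.5b_0u^2+r(-3.25-u+2.9375u^2).
\end{aligned}
$$

For $d=2$, the parameter bounds give

$$
\begin{aligned}
\Psi_0&\ge-5-8.8u+19.5u^2+a(16.7+u-5.75u^2)&&\ge1.34-8.42u+17.3u^2,\\
\Psi_1&\ge-1-8.8u+11.125u^2+a(10.45-u-8.5625u^2)&&\ge2.97-9.18u+7.87u^2 .
\end{aligned}
$$

For $d\ge3$, they give

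$$
\begin{aligned}
\Psi_0&\ge-4-8.8u+20.25u^2+r(11+u-2.75u^2)&&\ge1.5-8.3u+18.8u^2,\\
\Psi_1&\ge-8.8u+10.95u^2+r(4.75-u-1.5625u^2)&&\ge2.37-9.3u+10.16u^2 .
\end{aligned}
$$

All four quadratics on the right have negative discriminant. So $\Psi_0$ and $\Psi_1$ are bounded below by a positive constant. The last two terms of (11) are nonnegative and supply the required growth as $\omega\to0$ and as $u\to1$. ∎

### 2.3 Proof of Proposition 3

**Step 1: the borderline exponent.** Let $\eta=2b(1-a)/K$. If $\kappa>0$, then $\eta=2\nu(1-s)^2$. In all cases $0<\eta\le\frac25(1-a)^2$, because $b\le1-a$ and $K\ge5$.

Put $\varepsilon=\min(1,c_1/4)$ and

$$\tilde g=g+\varepsilon u,\qquad\phi=1-\nu\eta\tilde g\in[\tfrac12,1],\qquad U_0=\log|M|^2+\nu^{-1}\log\phi .$$

When $\nu=0$, the last term means $-\eta\tilde g$. Define

$$\mathcal QU=\mathcal LU+\tfrac\nu2|\partial U|^2,$$

so that $\mathcal Le^{\nu U}=\nu e^{\nu U}\mathcal QU$. By (7), or by the logarithmic version of (5) when $\nu=0$,

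$$\mathcal QU_0=\frac{\gamma^2\eta}{P\varpi\bar y\phi}\,J,\qquad J=\frac2\eta\,\Pi\big[\nu(1-s)^2-b(\varpi-1)\big]\phi-\mathcal A\tilde g .$$

By (8),

$$J\le\Pi-\mathcal A_0\tilde g-\frac{K}{1-a}\,\Pi\,(\varpi-1)\big[1+\eta(u\tilde g_u-\nu\tilde g)\big].$$

Now

$$u\tilde g_u-\nu\tilde g=(u-\nu v)k-\tfrac32u^2v+\varepsilon(1-\nu)u\ge-\tfrac32u^2 .$$

With $\zeta=(1-a)u$, the square bracket in the bound for $J$ is therefore at least $1-\zeta^2$. By (6), $\varpi-1\ge\zeta/(1-\zeta)$. The product of the two is at least $\zeta(1+\zeta)$, so Lemma 4 yields

$$J\le-c_1u\bar y-\varepsilon\mathcal A_0u .$$

From (9), $\mathcal A_0u\ge\bar u\bar y-2\bar uv-u\bar y\ge(1-4u)\bar y$. Hence $J\le-\varepsilon\bar y$, and

$$\mathcal QU_0\le-\frac{\gamma^2\eta\varepsilon}{P\varpi}. \tag{12}$$

**Step 2: gradient bounds.** Let $G$ be either $M$ or $|x|^\gamma-|x'|^\gamma$. Then $|G|\le|M|$. By (1), $|\partial G|\le C|M|/\rho$ and $|\nabla_xG|\le C|M|/D$. The first derivatives of $y$ are $O(1/\rho)$. Therefore

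$$|\partial U_0|\le C/\rho,\qquad|\nabla_xU_0|\le C/D. \tag{13}$$

**Step 3: raising the exponent.** By (12), $\rho^2\mathcal QU_0$ is negative, and it is bounded away from $0$ when $\ell$ is bounded. To handle large $|\ell|$, let $\psi=|x|^2|x'|^2/\rho^4$. The quantities $\rho|\partial\psi|$ and $\rho^2\mathcal L\psi$ are bounded. As $|\ell|\to\infty$ they tend uniformly to $0$ and to $\delta>0$ respectively, because $L|x|^2=\delta$.

For $U=U_0-\varepsilon'\psi$ we have

$$\mathcal QU=\mathcal QU_0-\varepsilon'\big(\mathcal L\psi+\nu\,\partial U_0\cdot\partial\psi\big)+\tfrac{\nu}2\varepsilon'^2|\partial\psi|^2 .$$

So for small $\varepsilon'>0$ we get $\mathcal QU\le-c_2/\rho^2$ with $c_2>0$. The function $U$ also satisfies (13).

Finally, set $F=e^{qU/2}$. Then

$$\mathcal LF=\tfrac q2F\Big[\mathcal QU+\tfrac{q-2\nu}4|\partial U|^2\Big].$$

Any $q>2\nu=2\kappa/\gamma$ sufficiently close to $2\nu$ has the required properties. ∎

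## 3. Stability across the singularity

In this section $0\le\kappa\le1/2$. Take $q$ from Proposition 3 and put $\alpha=q\gamma\in(2\kappa,2)$.

Let $S\le T$ be bounded stopping times, and let $\beta$ be a progressively measurable process. Call a continuous adapted process $\xi$ a *local solution on $[S,T]$ with forcing $\beta$* if it spends zero time at $0$ and

$$df(\xi_t)=\nabla f(\xi_t)\cdot(dB_t+\beta_t\,dt)+Lf(\xi_t)\,dt\qquad\text{on }[S,T] \tag{14}$$

for every $f\in C^2$ that vanishes near $0$. Every solution of (H) with an added drift $\beta$ is a local solution.

**Lemma 5.** *For each $\Lambda>0$ there exist $\rho_1>0$ and $C<\infty$ with the following property. Let $\epsilon>0$ and $\rho_0\le\rho_1$. Let $\xi,\xi'$ be local solutions with the same $B$ and with forcings $\beta,\beta'$. Evaluate $M,D,\rho$ at $(\xi,\xi')$. Suppose that on $\{S<T\}$, for almost every time in $[S,T]$,*

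$$\rho\le\rho_0,\qquad|\beta|,|\beta'|\le\Lambda,\qquad|\beta-\beta'|\le\Lambda\,(D/\rho+\epsilon).$$

*Then, on $\{S<T\}$,*

$$\mathbb E\big[|M_T|^q\mid\mathcal F_S\big]\le C\big(|M_S|^q+\epsilon^q\rho_0^\alpha\big).$$

*Proof.* Fix a smooth nondecreasing function $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

**Step 1: occupation bound.** Let $p>2\kappa$. Define a radial function $f_n$ by $f_n(0)=0$ and

$$f_n'(R)=2R^{1-\delta}\int_0^R\chi(nh)\,h^{p+\delta-3}\,dh .$$

Then $Lf_n=\chi(nR)R^{p-2}$, $\;0\le f_n'\le C\chi(nR)R^{p-1}$, and $0\le f_n\le CR^p$. For small $\rho_1$, the forcing term in (14) is at most half of $Lf_n$ in absolute value. Take conditional expectations and let $n\to\infty$ to get

$$\mathbb E\Big[\int_S^T|\xi_t|^{p-2}dt\;\Big|\;\mathcal F_S\Big]\le C\rho_0^p . \tag{15}$$

The same holds for $\xi'$. We use this only for $p\in\{\alpha,\gamma,2\}$.

**Step 2: Itô's formula through $0$.** Let $f$ be $|x|^2$, $|x|^\gamma$, or a component of $\Phi$. Its degree $p$ satisfies $p>1\ge2\kappa$. Apply (14) to $f(x)\chi(n|x|)$. These functions and their gradients converge uniformly to $f$ and $\nabla f$. The error in $Lf$ is at most $C|x|^{p-2}\mathbf 1_{\{|x|\le2/n\}}$. By (15), formula (14) therefore holds for $f$ itself.

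So the quantities (2) are Itô processes. A smooth function $V$ of them has, at almost every time, the drift

$$\mathcal L^\beta V:=\mathcal LV+\beta'\cdot\partial V+(\beta-\beta')\cdot\nabla_xV .$$

**Step 3: cutting off.** Set

$$V=F\,\chi\Big(\frac{|M|}{\epsilon\rho^\gamma}\Big),\qquad V_n=V\chi(n\rho),$$

and let both be $0$ on the diagonal. The function $V_n$ vanishes near the diagonal, so Step 2 applies to it.

On the set $\{|M|\ge\epsilon\rho^\gamma\}$, (1) gives $\epsilon\le CD/\rho$, and hence $|\beta-\beta'|\le CD/\rho$. On this set, (3) gives

$$\mathcal L^\beta F\le F\big(-c_0\rho^{-2}+C\rho^{-1}\big)\le0$$

if $\rho_1$ is small.

The two cutoffs are functions of $\Theta=\log(|M|/\rho^\gamma)$ and of $\Theta=\log\rho$ respectively. Their derivatives in $\Theta$ are bounded independently of $\epsilon$ and $n$. Since $\mathcal LM=0$ and $\mathcal L\rho^2=2\delta$, both choices of $\Theta$ satisfy $|\mathcal L^\beta\Theta|+|\partial\Theta|^2\le C\rho^{-2}$ on the same set. The product rule now gives

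$$\mathcal L^\beta V_n\le\frac{C|M|^q}{\rho^2}\big(\mathbf 1_{\{|M|\le2\epsilon\rho^\gamma\}}+\mathbf 1_{\{\rho\le2/n\}}\big)\le C\rho^{\alpha-2}\big(\epsilon^q+\mathbf 1_{\{\rho\le2/n\}}\big).$$

We have $\rho^{\alpha-2}\le|\xi|^{\alpha-2}$. By (15) and dominated convergence, the contribution of $\mathbf 1_{\{\rho\le2/n\}}$ vanishes as $n\to\infty$. This is where $\alpha>2\kappa$ is needed. Thus

$$\mathbb E[V_T\mid\mathcal F_S]\le V_S+C\epsilon^q\rho_0^\alpha .$$

The lemma follows, because $V\le C|M|^q$ and $|M|^q\le C(V+\epsilon^q\rho^\alpha)$. ∎

## 4. Proof of Theorem 2

**Weak existence for $\kappa<1/2$.** We follow the argument of [FJ]. Choose $p\in(\max(0,2\kappa),1)$. Let $X^n$ start at $x$ and solve the equation with drift $-cx/(|x|^2+n^{-2})$. Its generator, applied to $(|x|^2+n^{-2})^{p/2}$, gives at least

$$\tfrac p2(p-2\kappa)(|x|^2+n^{-2})^{p/2-1}.$$

Also $\mathbb E|X^n_t|^2\le|x|^2+td$. Therefore

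$$\sup_n\mathbb E\int_0^{t_0}\big(|X^n_t|^2+n^{-2}\big)^{p/2-1}dt\le C(1+|x|^2+t_0)^{p/2}. \tag{16}$$

The drifts are thus bounded in $L^{2-p}(dt\otimes d\mathbb P)$, and $2-p>1$. Hence the pairs $(X^n,B)$ are tight and the drifts are uniformly integrable. By Fatou's lemma, any limit $X$ satisfies (16) with integrand $|X_t|^{p-2}$, so it spends no time at $0$. In a Skorokhod representation the drifts converge almost everywhere, hence in $L^1$. So $X$ solves (H).

**Pathwise uniqueness for $0\le\kappa<1/2$.** The drift is locally Lipschitz off $0$, so two solutions can first separate only at $0$. Apply Lemma 5 from the separation time, with $\beta=\beta'=0$ and $M_S=0$, and let $\epsilon\downarrow0$. The solutions then agree until $\rho$ reaches $\rho_1$. So they never separate.

**Pathwise uniqueness for $\kappa<0$.** Now $\delta>2$, so solutions avoid $0$ at positive times. Only the initial condition $X_0=X'_0=0$ needs an argument. From (4),

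$$P\mathcal L\log w=2\kappa\gamma\Big[\cosh\ell-\frac{\cosh((\gamma-1)\ell)-1}{w}\Big]-(\gamma^2-1)\frac{(1-z^2)(w-w_1)}{w^2}.$$

We have $w\ge w_1$ and $\cosh((\gamma-1)\ell)-1\le(1-s)^2w$. Hence

$$P\mathcal L\log w\le2\kappa\gamma\big(1-(1-s)^2\big)\cosh\ell .$$

Moreover,

$$P|\partial\log w|^2\le2\gamma^2w_1\frac{A+z}{w}\le8\gamma^2\cosh\ell .$$

Since $\cosh\ell/P=\frac12(|x|^{-2}+|x'|^{-2})$, there are $p,c_3>0$ with $\mathcal L(w^p)\le-c_3|x|^{-2}w^p$ off the diagonal.

If the solutions meet at a positive time, they stay together. So for every $t_0>0$, conditionally on $\mathcal F_{t_0}$, the process

$$Z^{t_0}_t=w(X_t,X'_t)^p\exp\Big(c_3\int_{t_0}^t|X_h|^{-2}dh\Big),\qquad t\ge t_0,$$

is a nonnegative supermartingale.

Its initial values are tight as $t_0\downarrow0$. Indeed $w\le1+\cosh\gamma\ell$, and both $|X_{t_0}|/\sqrt{t_0}$ and $|X'_{t_0}|/\sqrt{t_0}$ have a fixed law on $(0,\infty)$. So for fixed $t$ the family $(Z^{t_0}_t)_{t_0<t}$ is tight. But $\int_0^t|X_h|^{-2}dh=\infty$ almost surely, by the law of the iterated logarithm for Bessel processes. Therefore $w(X_t,X_t')=0$, which means $X_t=X'_t$.

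The Yamada–Watanabe theorem now gives part 1.

**Part 2.** Suppose $\delta\le1$ and $X$ is a solution from $0$. Apply Itô's formula to $(|x|^2+n^{-2})^{1/2}$. Since $\int_0^t|X_h|^{-1}dh<\infty$, dominated convergence gives

$$|X_t|=\int_0^t\frac{X_h}{|X_h|}\cdot dB_h+\frac{\delta-1}2\int_0^t\frac{dh}{|X_h|}.$$

So $|X|$ is a nonnegative local supermartingale started at $0$, and $X\equiv0$. This is not a solution. ∎

**Remark (the endpoint).** Lemma 5 includes $\kappa=1/2$. It also allows the forcing $-\mu\,\xi/|\xi|$, because $\big|x/|x|-x'/|x'|\big|\le CD/\rho$. So the argument above proves pathwise uniqueness among *local* solutions when $c=(d-1)/2$. For $d=3$ this covers the drift $\nabla\log(e^{-\mu|x|}/|x|)$ of the ground-state point interaction diffusion, the time-homogeneous counterpart of the process in [M].

## 5. Proof of Theorem 1

Take $d=2$ and $c=\kappa=\theta/N\in(0,\frac12)$. Then $1<\gamma<2$.

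Say that a potential $\mathcal V$ on an open set $O\subset\mathbb R^{2N}$ is *of pair type* if the following holds near each $x_*\in O$. There are orthonormal coordinates

$$(\xi^0,\xi^1,\dots,\xi^m)\in\mathbb R^{2N-2m}\times(\mathbb R^2)^m,\qquad m\ge0,$$

centred at $x_*$, in which

$$\mathcal V=-c\sum_{j=1}^m\log|\xi^j|+\mathcal V_0. \tag{17}$$

Here $\mathcal V_0$ is smooth and invariant under each reflection $\xi^j\mapsto-\xi^j$, $j\ge1$.

System (KS) is $dX=dB+\nabla\mathcal V(X)\,dt$ with $\mathcal V=-c\sum_{i<i'}\log|x^i-x^{i'}|$. This potential is of pair type on $E$. Indeed, the pairs that coincide at $x_*\in E$ are disjoint. For each such pair take $\xi^j=(x^i-x^{i'})/\sqrt2$. The reflection of $\xi^j$ exchanges the two particles, so it preserves $\mathcal V$.

### 5.1 Pathwise uniqueness

**Proposition 6.** *Let $\mathcal V$ be of pair type on $O$. Two solutions of $dX=dB+\nabla\mathcal V(X)\,dt$ with the same noise and the same initial point agree as long as both remain in $O$.*

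*Proof.* Fix $x_*$ and coordinates as in (17). For $j\ge1$, let $M^j,D_j,\rho_j$ refer to the pair $(\xi^j,\xi'^j)$. For $j\geq 0$, let $\beta^j=\nabla_{\xi^j}\mathcal V_0$. Put

$$H=|\xi^0-\xi'^0|+\sum_{j=1}^m|M^j| .$$

If $i\ge1$ and $i\ne j$, then $\beta^j$ is even in $\xi^i$, so $|\nabla_{\xi^i}\beta^j|\le C|\xi^i|$. Also $\rho_iD_i\le C|M^i|$ near $x_*$, by (1) and $\gamma<2$. Hence there is $\Lambda$ such that, in a fixed neighbourhood of $x_*$,

$$|\beta^0-\beta'^0|\le\Lambda H,\qquad|\beta^j|\le\Lambda,\qquad|\beta^j-\beta'^j|\le\Lambda(D_j+H)\quad(j\ge1). \tag{18}$$

Let $\mathcal B$ be the open ball of radius $\rho_0/2$ about $x_*$. Here $\rho_0\le\min(1,1/(2\Lambda))$ is small and will be fixed below. Let $S_0=\inf\{t:X_t\ne X'_t\}$ and fix $t_0>0$. Let $\Gamma$ be the event that $S_0\le t_0$, that neither solution has left $O$ by time $S_0$, and that $X_{S_0}\in\mathcal B$.

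On $\Gamma$, let $S=S_0$, and let $T$ be the minimum of $S+\rho_0$ and the first time after $S$ at which either solution leaves $\mathcal B$. Off $\Gamma$, let $S=T=t_0$. For $\lambda\in(0,1)$, define on $\Gamma$

$$T_n=T\wedge\inf\{t\ge S:H_t\ge\lambda^n\},$$

and put $T_n=t_0$ off $\Gamma$.

On $\Gamma$ we have $H_S=0$. By (18), at time $T_n$,

$$|\xi^0-\xi'^0|\le\Lambda\rho_0\lambda^n\le\lambda^n/2 .$$

If $m=0$, this already excludes $T_n<T$. If $m\ge1$, then on $\{T_n<T\}$ some $j$ has $|M^j_{T_n}|\ge\lambda^n/(2m)$.

Apply Lemma 5 to each pair $(\xi^j,\xi'^j)$ on $[T_{n+1},T_n]$, with $\epsilon=\lambda^n$. Its hypotheses follow from (18) and $\rho_j\le\rho_0\le1$. Since $|M^j_{T_{n+1}}|\le\lambda^{n+1}$, Markov's inequality gives

$$\mathbb P(T_n<T)\le Cm(2m)^q\big(\lambda^q+\rho_0^\alpha\big)\,\mathbb P(T_{n+1}<T).$$

The constant $C$ does not depend on $n$, $\lambda$ or $\rho_0$. Choose $\lambda$ and $\rho_0$ so that the prefactor is at most $1/2$. Iterating gives $\mathbb P(T_n<T)=0$ for every $n$.

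So $H=0$ on $[S,T]$, almost surely on $\Gamma$. But $T>S$ on $\Gamma$, and the definition of $S_0$ then forces $\mathbb P(\Gamma)=0$. Countably many of the balls $\mathcal B$ cover $O$, and $t_0$ is arbitrary. ∎

### 5.2 Strong existence

Given $x_*\in E$, multiply $\mathcal V_0$ in (17) by a smooth radial cutoff that equals $1$ on a ball about $x_*$. The resulting potential $\widetilde{\mathcal V}$ is of pair type on all of $\mathbb R^{2N}$. To check this at another point, absorb the nonzero $\xi^j$ into $\xi^0$.

The equation for $\widetilde{\mathcal V}$ consists of independent copies of (H) and a Brownian motion, perturbed by a bounded drift. By Section 4 and Girsanov's theorem, it has a weak solution from every point. By Proposition 6 it is pathwise unique. The Yamada–Watanabe theorem, in the form [Ka, Theorem 21.14], then expresses its solution as a measurable, adapted function of the initial point and the noise.

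Let $\mathcal K\subset E$ be compact. Choose finitely many of these balls and $h>0$ such that every ball of radius $2h$ centred in $\mathcal K$ lies inside one of them. From a position in $\mathcal K$, run the corresponding strong solution until it has moved a distance $h$. Repeat this while the position is in $\mathcal K$.

The drift integrals over short times are uniformly small in probability. This follows from (16), Hölder's inequality and the uniform $L^2$ bound on the Girsanov densities. So there is $t_1>0$ such that each step lasts at least $t_1$ with conditional probability at least $1/2$. The steps therefore do not accumulate, and we obtain a strong solution of (KS) up to the exit from $\mathcal K$.

By Proposition 6, these solutions are consistent as $\mathcal K$ increases to $E$. They define a strong solution on $[0,\tau)$.

### 5.3 Global existence

For $N=2$ we have $E=\mathbb R^4$, so $\tau=\infty$.

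Let $N\ge3$ and $\theta\le2(N-2)/(N-1)$, which implies $\theta<N/2$. We use the following result, [FJ, Theorem 7], whose parameter is $\chi=4\pi\theta$.

> For these parameters, and for i.i.d. initial positions whose law has no atoms and a finite first moment, (KS) has a global weak solution with no triple collision.

Take Gaussian initial positions and condition on them. By uniqueness, $\tau=\infty$ almost surely for every starting point outside a Lebesgue-null Borel set $\mathcal N$.

Now start from any point of $E$. For almost every $t$, there is almost surely no collision at time $t$ on $\{t<\tau\}$. Fix such a $t$. On $\{t<\tau\}$, the path stays in a compact collision-free set during $[t',t]$, for some rational $t'<t$. There it agrees with a diffusion with bounded smooth drift. Girsanov's theorem and a countable union give

$$\mathbb P(t<\tau,\ X_t\in\mathcal N)=0 .$$

Restarting at time $t$ and using uniqueness, we get $\mathbb P(t<\tau<\infty)=0$. Since $\tau>0$, letting $t\downarrow0$ shows that $\tau=\infty$ almost surely. This completes the proof of Theorem 1. ∎

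## References

[BBC] R. Bass, K. Burdzy, Z.-Q. Chen, *Pathwise uniqueness for a degenerate stochastic differential equation*, Ann. Probab. 35 (2007).

[BK] S. E. Boutiah, D. Kinzebulatov, *Strong solutions of SDEs with critical discontinuities in diffusion coefficients*, arXiv:2608.28528.

[CM] J. Clark, B. Mian, *On planar Brownian motion singularly tilted through a point potential*, Electron. J. Probab.

[CP] P. Cattiaux, L. Pédèches, *The 2-D stochastic Keller–Segel particle model: existence and uniqueness*, ALEA 13 (2016), 447–463.

[FJ] N. Fournier, B. Jourdain, *Stochastic particle approximation of the Keller–Segel equation and two-dimensional generalization of Bessel processes*, Ann. Appl. Probab. 27 (2017), 2807–2861; arXiv:1507.01087.

[FT] N. Fournier, Y. Tardy, *Collisions of the supercritical Keller–Segel particle system*, J. Eur. Math. Soc., doi:10.4171/JEMS/1450.

[Ka] O. Kallenberg, *Foundations of Modern Probability*, 2nd ed., Springer, 2002.

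[KM] D. Kinzebulatov, K. R. Madou, *Strong solutions of SDEs with singular (form-bounded) drift via Röckner–Zhao approach*, arXiv:2306.04825.

[Kr] N. V. Krylov, *On strong solutions of Itô's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$*, arXiv:2111.13795.

[LZ] D. Luo, G. Zhao, *Strong solvability and its failure for critical SDEs*, arXiv:2610.41128.

[M] B. Mian, *Pathwise structure of the three-dimensional attractive one-point interaction diffusion*, arXiv:2606.08008.

[T] Y. Tardy, *Existence, uniqueness, Feller property and Dirichlet form of the Keller–Segel particle system up to blow up*, arXiv:2611.08207.

[vM] P. van Meurs et al., *Strong well-posedness of a singular SDE for signed Coulomb particles*, arXiv:2605.16788.

[Z] A. K. Zvonkin, *A transformation of the phase space of a diffusion process that removes the drift*, Math. USSR-Sb. 22 (1974).
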